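\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{eg}[defn]{Example}
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{que}[defn]{Question}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathbb M}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Two-dimensional operator spaces, dilations, and tensors of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $OS_n$ be the set of $n$-dimensional operator spaces with the completely bounded Banach--Mazur distance. Junge and Pisier (Geom. Funct. Anal., 5, 1995) proved that $OS_n$ is not separable for $n\geq3$, and left the case $n=2$ open. We settle this case. First, we construct a uniformly separated continuum of two-dimensional operator spaces, all of them Hilbertian and homogeneous. They come from weighted cyclic shifts that satisfy $BB^*+B^*B\leq I$ and have only trivial dilations satisfying this inequality. We also show that no ball in $OS_n$ is separable when $n\geq2$. Next, we prove that a $C^*$-norm on a tensor product of unital $C^*$-algebras is determined by the norms of the elements $1+a\otimes b$, where $a$ and $b$ are matrices over the two factors. Finally, we show that $\B(\ell_2)\otimes\B(\ell_2)$ carries exactly $2^{2^{\aleph_0}}$ $C^*$-norms, any two of which differ on a tensor of rank two, and that the operator Hilbert space $OH_2$ is not $1$-exact.
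\end{abstract}

\maketitle

\section{Introduction}

We write $\B(\HH)$ for the bounded operators on a complex Hilbert space $\HH$, $\M_n$ for the $n\times n$ matrices, and $\mathfrak c$ for $2^{\aleph_0}$. An \textit{operator space} is a closed subspace of some $\B(\HH)$, together with the norms that matrices over it inherit. Two $n$-dimensional operator spaces are compared by means of
\[
d_{\cb}(E,F)=\inf\{\|u\|_{\cb}\|u^{-1}\|_{\cb}: u:E\to F\text{ is a linear bijection}\}.
\]
The function $\log d_{\cb}$ is a metric on the set $OS_n$ of such spaces up to complete isometry. Two elementary facts about it are the following (see \cite[Chapter 21]{P03}).
\begin{itemize}
\item[(P1)] $OS_n$ has at most $\mathfrak c$ elements.
\item[(P2)] The $n$-dimensional subspaces of a separable operator space form a separable subset of $OS_n$.
\end{itemize}
A space in $OS_n$ is \textit{$1$-exact} if it is a limit of subspaces of matrix algebras. By (P2), the $1$-exact spaces form a separable set.

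The $n$-dimensional normed spaces form a compact metric space, and the situation for operator spaces is very different. For $n\geq3$, Pisier \cite{P95} found $n$-dimensional spaces that are not $1$-exact, among them the operator Hilbert space $OH_n$. In 1995, Junge and Pisier \cite{JP} proved that $OS_n$ is not separable for $n\geq3$. Following a route proposed by Kirchberg \cite{Ki}, they deduced that $\B(\ell_2)\otimes\B(\ell_2)$ has more than one $C^*$-norm. Quantitatively, let
\[
\lambda(n)=\sup\left\{\|z\|_{\max}/\|z\|_{\min}: 0\neq z\in\B(\ell_2)\otimes\B(\ell_2),\ \operatorname{rank}z\leq n\right\}.
\]
Their work and that of Haagerup and Thorbj{\o}rnsen \cite{HT} give
\[
\frac{n}{2\sqrt{n-1}}\leq\lambda(n)\leq\sqrt n .
\]
Later, Ozawa and Pisier \cite{OP} constructed $\mathfrak c$ distinct $C^*$-norms on $\B(\ell_2)\otimes\B(\ell_2)$. They reached the largest possible number, $2^{\mathfrak c}$, when one factor is replaced by $\prod_n\M_n$.

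These arguments give nothing for $n=2$, because they use spans of $n$ unitaries, and the span of two unitaries embeds in a commutative $C^*$-algebra. The separability of $OS_2$ was left undecided in \cite{JP} and in \cite[Chapter 21]{P03}, and to our knowledge it has remained open. The closest recent progress is the negative solution of the Smith--Ward problem by Scherer \cite{Sch} and its generalization by Harris \cite{Ha}. They construct three-dimensional hyperrigid operator systems without the lifting property. The idea of storing noncommuting operators rigidly inside one block operator appears in their work. It also follows from their results, by duality, that some two-dimensional space is not $1$-exact, and we do not claim that fact.

In this article we prove that $OS_2$ is not separable. More precisely, there are $\delta>0$ and $\mathfrak c$ homogeneous Hilbertian spaces of dimension two whose mutual distances are at least $1+\delta$ (Theorem \ref{main}). Moreover, every ball in $OS_n$, $n\geq2$, has density character $\mathfrak c$ (Theorem \ref{local}). We then show that tensors of rank two distinguish any two $C^*$-norms, provided that matrices over the factors are allowed (Theorem \ref{ranktwo}). In particular $\lambda(2)>1$. We also find the exact number of $C^*$-norms on $\B(\ell_2)\otimes\B(\ell_2)$ (Theorem \ref{count}).

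Our starting point is the study of the matricial range of the $3\times3$ Jordan block by Dey, Dhang and Mukherjee \cite{DDM}. They showed that the equation $BB^*+B^*B=I$ reduces $B$ to $2\times2$ blocks. They also showed that the inequality $BB^*+B^*B\leq I$ cannot always be dilated to the equation, because equality on two coordinates of a cyclic $3\times3$ shift already forbids any dilation at the third. We apply this obstruction to shifts with operator weights. The slack in the third coordinate leaves room for an arbitrary unitary representation of the modular group, and the obstruction turns out to be stable, with constants independent of the representation. We then separate representations by a spectral gap, as in \cite{Vo,JP,P14}.

Section \ref{prelim} fixes the notation and the representations that we use. Section \ref{dilation} contains the dilation estimate, and Section \ref{nonsep} derives the non-separability theorems from it. Tensors of rank two are treated in Section \ref{rank}, and the $C^*$-norms on $\B(\ell_2)\otimes\B(\ell_2)$ are counted in Section \ref{norms}. Section \ref{remarks} deals with $OH_2$ and ends with some remarks and a question.

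\section{Preliminaries}\label{prelim}

This section collects the definitions and known results needed later. General references are \cite{Pa,P03,BO}.

\begin{defn}
An operator space $E$ is \textit{Hilbertian} if it is isometric to a Hilbert space. It is \textit{homogeneous} if $\|u\|_{\cb}=\|u\|$ for every bounded linear map $u:E\to E$.
\end{defn}

For self-adjoint $Y$, let $\lambda_1(Y)$ be the largest point of the spectrum. The \textit{numerical radius} of an operator $Y$ is $w(Y)=\sup_\theta\lambda_1(\Re(e^{i\theta}Y))$. The trace $\tr$ and the Hilbert--Schmidt norm $\|\cdot\|_2$ are not normalized. We identify $\KK\otimes\overline{\LL}$ with the Hilbert--Schmidt operators from $\LL$ to $\KK$, so that $a\otimes\overline b$ acts as $\xi\mapsto a\xi b^*$. Recall that a map of rank one between operator spaces satisfies $\|u\|_{\cb}=\|u\|$.

\begin{lem}[{\cite[Theorems 8.2 and 8.4]{Pa}}]\label{factor}
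Let $E\subseteq\B(\KK)$, and let $\varphi:E\to\B(\LL)$ be nonzero and completely bounded. There are a unital $*$-representation $\pi$ of $\B(\KK)$ and isometries $V,W$ such that $\varphi(x)=\|\varphi\|_{\cb}\,W^*\pi(x)V$ for $x\in E$.
\end{lem}

The next lemma is a form of the Araki--Yamagami inequality \cite{AY}.

\begin{lem}\label{modulus}
Let $V,W:\LL\to\KK$ have finite rank, and let $Z\in\B(\KK)$ and $z\in\B(\LL)$. Then
\[
\big\|Z|V^*|-|W^*|Z\big\|_2^2+\big\|z|V|-|W|z\big\|_2^2\leq\|ZV-Wz\|_2^2+\|Z^*W-Vz^*\|_2^2 .
\]
\end{lem}

\begin{proof}
Put $Y=Z\oplus z$ and $D_V=\left(\begin{smallmatrix}0&V\\V^*&0\end{smallmatrix}\right)$, so that $|D_V|=|V^*|\oplus|V|$. The claim is that $\|Y|D_V|-|D_W|Y\|_2\leq\|YD_V-D_WY\|_2$. In eigenbases of $D_V$ and $D_W$ this holds entry by entry, since $\big||s|-|t|\big|\leq|s-t|$.
\end{proof}

The modular group $\Gamma=PSL_2(\mathbb Z)$ is generated by an element $\sigma$ of order two and an element $\upsilon$ of order three. We use Selberg's theorem in the following form.

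\begin{thm}[{Selberg; see \cite[Sections 4.3 and 4.4]{Lu}}]\label{selberg}
There is $\kappa\in(0,1)$ with the following property. If $\rho$ is a unitary representation of $\Gamma$ whose kernel contains a principal congruence subgroup, and $f$ is orthogonal to the invariant vectors, then
\[
\|\rho(\sigma)f-f\|^2+\|\rho(\upsilon)f-f\|^2\geq2\kappa\|f\|^2 .
\]
\end{thm}

Choose primes $d_m\geq5$ with $d_{m+1}\geq2^md_m$ for $m\geq1$. Let $\rho_m$ be the representation of $\Gamma$ on the space $\HH_m$ of functions of mean zero on the projective line over $\mathbb F_{d_m}$. It has dimension $d_m$, and it is irreducible because the action is doubly transitive. After passing to a subsequence, we may assume that $d_m^{-1}\tr\rho_m$ converges pointwise on $\Gamma$.

From now on $\HH=\bigoplus_m\HH_m$. Let $P_m$ be the projection onto $\HH_m$, and put $P_\Lambda=\sum_{m\in\Lambda}P_m$ for $\Lambda\subseteq\mathbb N$. Define
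\[
X_1=\bigoplus_m\rho_m(\sigma),\qquad X_2=\bigoplus_m\Re\rho_m(\upsilon),\qquad X_3=\bigoplus_m\Im\rho_m(\upsilon).
\]
These are self-adjoint contractions with $X_1^2+X_2^2+X_3^2=2I$.

\begin{lem}\label{gap}
For a Hilbert--Schmidt operator $\xi$ on $\HH$, put $\Pi\xi=\sum_md_m^{-1}\tr(P_m\xi)P_m$. Then
\begin{equation}\label{poincare}
\sum_{j=1}^3\|X_j\xi-\xi X_j\|_2^2\geq2\kappa\|\xi-\Pi\xi\|_2^2 .
\end{equation}
If $\Lambda,\Lambda'\subseteq\mathbb N$ are disjoint, then on $\HH\otimes\overline\HH$ we have
\begin{equation}\label{mingap}
\lambda_1\Big(\sum_{j=1}^3P_\Lambda X_j\otimes\overline{P_{\Lambda'}X_j}\Big)\leq2-\kappa .
\end{equation}
\end{lem}

\begin{proof}
Let $U$ be the unitary $X_2+iX_3$. By the parallelogram law, the left side of \eqref{poincare} equals $\|X_1\xi X_1-\xi\|_2^2+\|U\xi U^*-\xi\|_2^2$. Apply Theorem \ref{selberg} to each $\rho_l\otimes\overline{\rho_m}$, and use Schur's lemma to identify the invariant vectors. This gives \eqref{poincare}. If $\xi=P_\Lambda\xi P_{\Lambda'}$, then $\Pi\xi=0$, and the left side of \eqref{poincare} is $4\|\xi\|_2^2-2\sum_j\langle X_j\xi X_j,\xi\rangle$. This gives \eqref{mingap}.
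\end{proof}

For a free ultrafilter $\omega$ on $\mathbb N$, let $(\mathcal M_\omega,\tau)$ be the tracial ultraproduct of the algebras $\B(\HH_m)$, and let
\[
\theta_\omega:\B(\HH)\to\mathcal M_\omega,\qquad\theta_\omega(a)=(P_ma|_{\HH_m})_m .
\]
This map is unital and completely positive, and it is multiplicative on block diagonal operators. Since the characters converge, the joint distribution of the elements $\dot X_j=\theta_\omega(X_j)$ does not depend on $\omega$. We may therefore regard the von Neumann algebra $\mathcal N$ that they generate as a subalgebra of every $\mathcal M_\omega$.

Our construction grows out of the following example.

\begin{eg}[{\cite[Example 4.10]{DDM}}]\label{source}
Let $t=1/\sqrt3$ and
\[
B=\begin{pmatrix}0&0&t\\\sqrt{1-t^2}&0&0\\0&t&0\end{pmatrix}.
\]
Then $BB^*+B^*B=\diag(1,1,2t^2)\leq I$, but no dilation $\widetilde B$ of $B$ satisfies $\widetilde B\widetilde B^*+\widetilde B^*\widetilde B=I$.
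\end{eg}

\section{Dilations of a cyclic shift with operator weights}\label{dilation}

Here we replace the weights in Example \ref{source} by operators. For $m\in\mathbb N$, write $S=\rho_m(\sigma)$ and $U=\rho_m(\upsilon)$, and set
\[
T=\Big(\frac{3I+S}{10}\Big)^{1/2},\qquad C=(I-T^2)^{1/2},\qquad
B_m=\begin{pmatrix}0&0&T\\C&0&0\\0&UT&0\end{pmatrix}\in\B(\HH_m^3).
\]
The spectra of $T^2$ and $C^2$ lie in $\{\frac15,\frac25\}$ and $\{\frac35,\frac45\}$ respectively, and
\begin{equation}\label{squares}
B_mB_m^*=\diag(T^2,C^2,UT^2U^*),\qquad B_m^*B_m=\diag(C^2,T^2,T^2).
\end{equation}
Thus $B_mB_m^*+B_m^*B_m\leq I$, with equality on the first two coordinates.

Call a pair $Z=(Z_1,Z_2)$ of operators \textit{admissible} if $\sum_jZ_j^*Z_j\leq I$ and $\sum_jZ_jZ_j^*\leq I$. The pair $z^m=(B_m,B_m^*)$ is admissible. The unitary group $\mathbb U_2$ acts on pairs by $(gZ)_j=g_{j1}Z_1+g_{j2}Z_2$, and this action leaves both sums unchanged. For nonempty $\Lambda\subseteq\mathbb N$, define an admissible pair and an operator space by
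\[
(e_1^\Lambda,e_2^\Lambda)=\bigoplus_{l\in\Lambda}\ \bigoplus_{g\in\mathbb U_2}gz^l,\qquad E_\Lambda=\operatorname{span}\{e_1^\Lambda,e_2^\Lambda\}.
\]
The goal of the section is the following estimate.

\begin{thm}\label{separation}
There is $\delta>0$ such that, whenever $m\notin\Lambda$, the linear map $\varphi:E_\Lambda\to\B(\HH_m^3)$ with $\varphi(e_1^\Lambda)=B_m$ and $\varphi(e_2^\Lambda)=B_m^*$ satisfies $\|\varphi\|_{\cb}\geq1+\delta$.
\end{thm}

The proof rests on three lemmas. The first is a stable version of the obstruction in Example \ref{source}.

\begin{lem}\label{rigid}
Let $z=z^m$, let $Z$ be an admissible pair on $\KK$, and let $V,W:\HH_m^3\to\KK$ be isometries. Suppose that $z_j=(1+\eta)W^*Z_jV$ for $j=1,2$, where $\eta\geq0$. Then the operators
\[
F_j=Z_jV-Wz_j,\qquad G_j=Z_j^*W-Vz_j^*
\]
have norm at most $10\sqrt\eta$.
\end{lem}

\begin{proof}
Let $f$ be a unit vector whose third coordinate is zero, so that $\sum_jz_j^*z_jf=f$. Put $R=\sum_jZ_j^*Z_j$. Expanding the squares gives
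\[
\sum_j\|F_jf\|^2+\langle(I-R)Vf,Vf\rangle=2-\frac2{1+\eta}\leq2\eta .
\]
Since $0\leq R\leq I$, both $\sum_j\|F_jf\|^2$ and $\|(I-R)Vf\|^2$ are at most $2\eta$. Next, the definitions give
\[
RVf=\sum_jZ_j^*F_jf+\sum_jG_jz_jf+Vf .
\]
The row $(Z_1^*\ Z_2^*)$ is a contraction, so
\begin{equation}\label{relG}
\|G_1B_mf+G_2B_m^*f\|\leq2\sqrt{2\eta}.
\end{equation}
The hypotheses are unchanged if we pass to adjoints and exchange $V$ and $W$. Hence also $\sum_j\|G_jf\|^2\leq2\eta$ and
\begin{equation}\label{relF}
\|F_1B_m^*f+F_2B_mf\|\leq2\sqrt{2\eta}.
\end{equation}

It remains to control the third coordinate. Let $h\in\HH_m$ be a unit vector. For $f=(0,h,0)$ we have $B_mf=(0,0,UTh)$ and $B_m^*f=(Ch,0,0)$. So \eqref{relG} yields $\|G_1(0,0,UTh)\|\leq3\sqrt{2\eta}$. For $f=(h,0,0)$ we have $B_mf=(0,Ch,0)$ and $B_m^*f=(0,0,Th)$. So $\|G_2(0,0,Th)\|\leq3\sqrt{2\eta}$. As $\|T^{-1}\|\leq\sqrt5$, each $G_j$ has norm at most $\sqrt{90\eta}$ on the third coordinate. Therefore $\|G_j\|^2\leq2\eta+90\eta$. The same two choices of $f$ in \eqref{relF} give the bound for $F_j$.
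\end{proof}

Let $Z$ be a pair on $\KK$, and let $z$ be a pair on a finite-dimensional space $\LL$. For $V,W:\LL\to\KK$, put
\[
\Delta_{Z,z}(V,W)=\sum_{j=1}^2\big(\|Z_jV-Wz_j\|_2^2+\|Z_j^*W-Vz_j^*\|_2^2\big).
\]

\begin{lem}\label{scalar}
There is a constant $K$ such that, for all $m$ and all $V,W\in\B(\HH_m^3)$, some $\mu\in\mathbb C$ satisfies
\[
\|V-\mu I\|_2^2+\|W-\mu I\|_2^2\leq K\,\Delta_{z^m,z^m}(V,W).
\]
\end{lem}

\begin{proof}
Write $B=B_m$. The notation $Y\approx Y'$ will mean that $\|Y-Y'\|_2$ is at most an absolute constant times $\Delta_{z^m,z^m}(V,W)^{1/2}$. Fix $s\in\{1,-1\}$ and put $Y=V+sW$. The four terms of $\Delta$ give
\[
BY\approx sYB,\qquad B^*Y\approx sYB^*.
\]
Consequently $AY\approx YA$ whenever $A$ is a fixed polynomial in $B^*B$ or in $BB^*$. Take the cubic polynomial that equals $0$ at $\frac15,\frac25$ and $1$ at $\frac35,\frac45$. By \eqref{squares}, its values at $B^*B$ and $BB^*$ are the first two coordinate projections. Thus $Y\approx\diag(Y_1,Y_2,Y_3)$, where the $Y_i$ are the diagonal blocks of $Y$.

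Taking $A=B^*B$ now gives $SY_i\approx Y_iS$ for each $i$. The same holds with $T$ or $C$ in place of $S$, since these are fixed linear combinations of $I$ and $S$. The three nonzero blocks of $BY\approx sYB$ read
\[
CY_1\approx sY_2C,\qquad TY_3\approx sY_1T,\qquad UTY_2\approx sY_3UT .
\]
The inverses of $C$ and $T$ are uniformly bounded, so
\[
Y_2\approx sY_1,\qquad Y_3\approx sY_1,\qquad UY_1\approx sY_1U .
\]
If $s=-1$, then $U^3=I$ gives $Y_1\approx-Y_1$, and so $V-W\approx0$. If $s=1$, then Theorem \ref{selberg} for $\rho_m\otimes\overline{\rho_m}$ gives $Y_1\approx2\mu I$ for some $\mu$, and so $V+W\approx2\mu I$.
\end{proof}

\begin{lem}\label{lower}
There is $\gamma>0$ such that, for all $l\neq m$, all $g\in\mathbb U_2$ and all $V,W:\HH_m^3\to\HH_l^3$,
\[
\Delta_{gz^l,z^m}(V,W)\geq\gamma\big(\|V\|_2^2+\|W\|_2^2\big).
\]
\end{lem}

\begin{proof}
Since $g$ is unitary, $\Delta_{gz^l,gz^l}=\Delta_{z^l,z^l}$. Lemma \ref{modulus} therefore gives
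\[
\Delta_{z^l,z^l}(|V^*|,|W^*|)+\Delta_{z^m,z^m}(|V|,|W|)\leq2\Delta_{gz^l,z^m}(V,W).
\]
Let $(A_1,A_2)$ be $(|V^*|,|W^*|)$ if $l>m$, and $(|V|,|W|)$ if $l<m$. By Lemma \ref{scalar}, some $\mu$ satisfies
\[
\sum_i\|A_i-\mu I\|_2^2\leq2K\Delta_{gz^l,z^m}(V,W).
\]
The numbers $d_l$ and $d_m$ differ by a factor of at least two, so the kernel of $A_i$ has at least half the dimension of the space on which $A_i$ acts. Hence $\|\mu I\|_2\leq\sqrt2\|A_i-\mu I\|_2$, and so $\|A_i\|_2\leq3\|A_i-\mu I\|_2$. Since $\|A_1\|_2=\|V\|_2$ and $\|A_2\|_2=\|W\|_2$, we may take $\gamma=1/(18K)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{separation}}]
By \eqref{squares}, the column with entries $e_1^\Lambda,e_2^\Lambda$ has norm one, and so does its image under $\varphi$. Thus $\|\varphi\|_{\cb}=1+\eta$ with $\eta\geq0$. Take $\pi,V,W$ from Lemma \ref{factor}, and put $Z_j=\pi(e_j^\Lambda)$. This pair is admissible, so Lemma \ref{rigid} gives
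\[
\Delta_{Z,z^m}(V,W)\leq4\cdot100\eta\cdot3d_m .
\]

For any pair $Y$, the form $\Delta_{Y,z^m}$ is the quadratic form of a $6d_m\times6d_m$ matrix whose entries are fixed polynomials in $Y_j$ and $Y_j^*$. Lemma \ref{lower} says that this matrix is at least $\gamma I$ when $Y=gz^l$ with $l\in\Lambda$. Such an inequality passes to direct sums and is preserved by unital $*$-representations, so it holds for $Y=Z$. As $V$ and $W$ are isometries, we get $\Delta_{Z,z^m}(V,W)\geq6d_m\gamma$. The theorem follows with $\delta=\gamma/200$.
\end{proof}

\section{Non-separability of the space of two-dimensional operator spaces}\label{nonsep}

We can now answer the question left open by Junge and Pisier. Throughout this section, $\delta$ is the constant of Theorem \ref{separation}.

\begin{thm}\label{main}
The two-dimensional operator spaces $E_\Lambda$, $\emptyset\neq\Lambda\subseteq\mathbb N$, are Hilbertian and homogeneous, and
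\[
d_{\cb}(E_\Lambda,E_{\Lambda'})\geq1+\delta\qquad\text{whenever }\Lambda\neq\Lambda'.
\]
In particular, $OS_2$ is not separable.
\end{thm}

One lemma is needed. Its last assertion is a special case of a result of Zhang \cite{Zh}, and we include the short argument.

\begin{lem}\label{homog}
Each $E_\Lambda$ is Hilbertian and homogeneous, and the coordinate functionals of the basis $e_1^\Lambda,e_2^\Lambda$ have norm at most $2$. If $\iota:E_\Lambda\to E_{\Lambda'}$ sends $e_j^\Lambda$ to $e_j^{\Lambda'}$, then $d_{\cb}(E_\Lambda,E_{\Lambda'})=\|\iota\|_{\cb}\|\iota^{-1}\|_{\cb}$.
\end{lem}

\begin{proof}
A unitary change of basis permutes the summands in the definition of $E_\Lambda$, so it is a complete isometry. Hence the norm is $\|e_1^\Lambda\|$ times the Euclidean norm of the coordinates. Moreover $\|e_1^\Lambda\|\geq\|B_l\|>\frac12$ for $l\in\Lambda$. Every contraction in $\M_2$ is a convex combination of unitaries, so $E_\Lambda$ is homogeneous.

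Let $u:E_\Lambda\to E_{\Lambda'}$ be a linear bijection. After unitary changes of basis, its matrix is $\diag(s_1,s_2)$ with $s_j>0$. The matrix $\diag(s_2,s_1)$ defines a map with the same completely bounded norm. Averaging the two, and doing the same for $u^{-1}$, we obtain
\[
\|u\|_{\cb}\|u^{-1}\|_{\cb}\geq\frac{s_1+s_2}2\cdot\frac{s_1^{-1}+s_2^{-1}}2\,\|\iota\|_{\cb}\|\iota^{-1}\|_{\cb}\geq\|\iota\|_{\cb}\|\iota^{-1}\|_{\cb}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
By symmetry, we may choose $m\in\Lambda'\setminus\Lambda$. Composing $\iota$ with the compression to the summand $z^m$ gives the map of Theorem \ref{separation}. Hence $\|\iota\|_{\cb}\geq1+\delta$. The column formed by the basis has norm one in both spaces, so $\|\iota^{-1}\|_{\cb}\geq1$. Now apply Lemma \ref{homog}.
\end{proof}

The same phenomenon occurs near every operator space of finite dimension at least two.

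\begin{thm}\label{local}
For $n\geq2$, every nonempty open subset of $OS_n$ has density character $\mathfrak c$.
\end{thm}

Fix an $n$-dimensional space $E\subseteq\B(\KK)$ and $\eps\in(0,1]$. Choose an Auerbach basis $f_1,\dots,f_n$ of $E$, so that the $f_j$ and their coordinate functionals have norm one. For nonempty $\Lambda$, put $B_\Lambda=\bigoplus_{l\in\Lambda}B_l$, and let $F_\Lambda$ be the span of
\[
f_1^\Lambda=f_1\oplus(1+\eps)I,\qquad f_2^\Lambda=f_2\oplus\eps B_\Lambda,\qquad f_j^\Lambda=f_j\oplus0\quad(j\geq3).
\]
The map $f_j\mapsto f_j^\Lambda$ has completely bounded norm at most $1+2\eps$, and its inverse is completely contractive. So $d_{\cb}(E,F_\Lambda)\leq1+2\eps$, and the coordinate functionals on $F_\Lambda$ have norm at most one.

\begin{lem}\label{based}
There is $\eta_0>0$, depending only on $\eps$, such that the map $f_j^\Lambda\mapsto f_j^{\Lambda'}$ has completely bounded norm at least $1+\eta_0$ whenever $\Lambda'\not\subseteq\Lambda$.
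\end{lem}

\begin{proof}
Choose $m\in\Lambda'\setminus\Lambda$, and compose the map with the compression to $\HH_m^3$. The resulting map $\psi$ satisfies $\psi(f_1^\Lambda)=(1+\eps)I$ and $\psi(f_2^\Lambda)=\eps B_m$. Thus $\|\psi\|_{\cb}=1+\eta$ with $\eta\geq0$, and it suffices to bound $\eta$ from below.

Write $\psi=(1+\eta)W^*\pi(\cdot)V$ as in Lemma \ref{factor}. Put $P=\pi(0\oplus I)$ and $Q=I-P$. For a unit vector $h$, evaluation at $f_1^\Lambda/(1+\eps)$ gives
\begin{align*}
\frac1{1+\eta}&\leq\Re\langle PVh,PWh\rangle+\frac{\|QVh\|\,\|QWh\|}{1+\eps}\\
&\leq1-\frac12\|P(V-W)h\|^2-\frac\eps4\big(\|QVh\|^2+\|QWh\|^2\big).
\end{align*}
Hence $\|P(V-W)\|^2\leq2\eta$, and $\|QV\|^2,\|QW\|^2\leq4\eta/\eps$. Let $\Phi(x)=V^*\pi(0\oplus x)V$, which is a completely positive contraction. Evaluation at $f_2^\Lambda$ now gives
\[
\|\Phi(B_\Lambda)-B_m\|\leq r:=\eta+4\eta/\eps^2+\sqrt{2\eta}.
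\]
The map $e_1^\Lambda\mapsto\Phi(B_\Lambda)$, $e_2^\Lambda\mapsto\Phi(B_\Lambda)^*$ is completely contractive. By Lemma \ref{homog}, it differs from the map of Theorem \ref{separation} by at most $4r$ in completely bounded norm. So $4r\geq\delta$, which bounds $\eta$ from below in terms of $\eps$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{local}}]
By (P1), and since $E$ and $\eps$ are arbitrary, it is enough to show that no set $\mathcal D\subseteq OS_n$ of cardinality less than $\mathfrak c$ has all the $F_\Lambda$ in its closure. Suppose that such a set exists, and choose $t>0$ with $(1+t)^2<1+\eta_0$. Then there is $G\in\mathcal D$ such that, for infinitely many $\Lambda$, some $u_\Lambda:F_\Lambda\to G$ satisfies $\|u_\Lambda\|_{\cb}\leq1$ and $\|u_\Lambda^{-1}\|_{\cb}\leq1+t$.

The tuples $(u_\Lambda f_j^\Lambda)_j$ lie in a compact subset of $G^n$. So two distinct sets $\Lambda,\Lambda'$ satisfy $\sum_j\|u_\Lambda f_j^\Lambda-u_{\Lambda'}f_j^{\Lambda'}\|\leq t$, and we may assume that $\Lambda'\not\subseteq\Lambda$. For the map $\iota:f_j^\Lambda\mapsto f_j^{\Lambda'}$ we get $\|u_{\Lambda'}\iota-u_\Lambda\|_{\cb}\leq t$. Hence $\|\iota\|_{\cb}\leq(1+t)^2$, contrary to Lemma \ref{based}.
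\end{proof}

\begin{cor}
Let $n\geq2$, and let $X$ be a separable operator space. The $n$-dimensional subspaces of $X$ form a nowhere dense subset of $OS_n$. In particular, the $1$-exact spaces are nowhere dense, and so are the subspaces of the full $C^*$-algebra $C^*(\mathbb F_\infty)$ of the free group.
\end{cor}

\begin{proof}
The closure of this set is separable by (P2), so it has empty interior by Theorem \ref{local}.
\end{proof}

\section{$C^*$-norms on tensors of rank two}\label{rank}

We turn to tensor products. Let $\mathcal A_1,\mathcal A_2$ be unital $C^*$-algebras. A unital $*$-representation $\pi$ of the algebraic tensor product $\mathcal A_1\otimes\mathcal A_2$ acts entrywise on $\M_k(\mathcal A_1)\otimes\M_k(\mathcal A_2)=\M_{k^2}(\mathcal A_1\otimes\mathcal A_2)$. We write $w_\pi(z)=w(\pi(z))$. For a $C^*$-norm $\alpha$, both $\|z\|_\alpha$ and $w_\alpha(z)$ are computed in a faithful representation of the completion.

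\begin{thm}\label{ranktwo}
For $C^*$-norms $\alpha,\beta$ on $\mathcal A_1\otimes\mathcal A_2$, the following conditions are equivalent.
\begin{enumerate}
\item $\|z\|_\alpha\leq\|z\|_\beta$ for all $z\in\mathcal A_1\otimes\mathcal A_2$.
\item $\|1+a\otimes b\|_\alpha\leq\|1+a\otimes b\|_\beta$ for all $k$, $a\in\M_k(\mathcal A_1)$ and $b\in\M_k(\mathcal A_2)$.
\item $w_\alpha(a\otimes b)\leq w_\beta(a\otimes b)$ for all such $k$, $a$ and $b$.
\end{enumerate}
\end{thm}

The proof uses Jordan blocks with operator weights. For a tuple $x=(x_1,\dots,x_n)$ of self-adjoint contractions, put
\[
c_j(x)=(1+x_j)^{1/2},\quad s_j(x)=(1-x_j)^{1/2}\quad(1\leq j\leq n),\qquad c_0(x)=s_{n+1}(x)=2^{1/4}.
\]
Let $J(x)$ be the matrix indexed by $0,\dots,n+1$ whose $(j,j+1)$ entry is $c_j(x)s_{j+1}(x)$ and whose other entries vanish. This factorization is modelled on Ando's description of operators of numerical radius one \cite{An}. The next lemma recovers an arbitrary self-adjoint tensor as a second-order term, in the manner of the perturbation gadgets of \cite{KKR}.

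\begin{lem}\label{jordan}
Let $x$ and $y$ be $n$-tuples of self-adjoint contractions in $\mathcal A_1$ and $\mathcal A_2$, and let $\pi$ be a unital $*$-representation of $\mathcal A_1\otimes\mathcal A_2$. Then, as $\eps\downarrow0$,
\[
w_\pi\big(J(\eps x)\otimes J(\eps y)\big)=1+\frac{\eps^2}{n+1}\,\lambda_1\Big(\sum_{j=1}^n\pi(x_j\otimes y_j)\Big)+O(\eps^3).
\]
The left side is also the norm of the real part of $\pi(J(\eps x)\otimes J(\eps y))$.
\end{lem}

\begin{proof}
All implied constants depend only on $n$. Grouping the index pairs $(i,j)$ by the value of $l=i-j$ splits $\pi(J(\eps x)\otimes J(\eps y))$ into a direct sum of weighted Jordan blocks $T_l$, $|l|\leq n+1$. Each $T_l$ is unitarily equivalent to $e^{i\theta}T_l$ for every $\theta$. Hence $w(T_l)=\lambda_1(\Re T_l)=\|\Re T_l\|$, which proves the last assertion.

Let $l\neq0$ and $\eps=0$. Then $T_l$ is zero, or has the single weight $\sqrt2$, or has the scalar weights $(2^{1/4},1,\dots,1,2^{1/4})$. The real part of a block with weights $(\sqrt2,1,\dots,1,\sqrt2)$ has the positive eigenvector $(2^{-1/2},1,\dots,1,2^{-1/2})$ with eigenvalue $1$. By the Perron--Frobenius theorem, decreasing the end weights decreases the largest eigenvalue strictly. So $w(T_l)<1$ in all three cases. By continuity, $w(T_l)$ stays below a constant smaller than one when $\eps$ is small.

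It remains to study $T_0$. Put $h_j=\pi(x_j\otimes y_j)$ and $h=\sum_jh_j$, and let
\[
C_j=\pi\big(c_j(\eps x)\otimes c_j(\eps y)\big),\qquad S_j=\pi\big(s_j(\eps x)\otimes s_j(\eps y)\big).
\]
The weights of $T_0$ are $C_jS_{j+1}$. We have $C_0=S_{n+1}=\sqrt2I$. For $1\leq j\leq n$, both $C_j$ and $S_j$ equal $I+O(\eps)$, and
\[
C_j^2+S_j^2=2I+2\eps^2h_j .
\]
For a unit vector $f=(f_0,\dots,f_{n+1})$, define $D\geq0$ by $D^2=\sum_{j=0}^n\|C_jf_j-S_{j+1}f_{j+1}\|^2$. Expanding $D^2$ gives the identity
\[
\Re\langle T_0f,f\rangle=1+\eps^2\sum_{j=1}^n\langle h_jf_j,f_j\rangle-\frac{D^2}2 .
\]
Up to errors $O(D+\eps)$, the vectors $f_1,\dots,f_n$ equal $f_1$, and $f_0,f_{n+1}$ equal $f_1/\sqrt2$. Therefore $(n+1)\|f_1\|^2=1+O(D+\eps)$ and
\begin{equation}\label{form}
\Re\langle T_0f,f\rangle=1+\eps^2\langle hf_1,f_1\rangle+O(\eps^2D+\eps^3)-\frac{D^2}2 .
\end{equation}
Since $c\eps^2D-D^2/2\leq c^2\eps^4/2$ for every constant $c$, this gives the required upper bound for $w(T_0)$.

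For the lower bound, prescribe the direction of $f_1$. The operators $C_j,S_j$ are invertible, so we can solve the equations $C_jf_j=S_{j+1}f_{j+1}$ and then normalize $f$. Now $D=0$, and we take the supremum in \eqref{form} over the direction of $f_1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{ranktwo}}]
(1)$\Rightarrow$(2): The identity extends to a $*$-homomorphism between the completions, and this is completely contractive.

(2)$\Rightarrow$(3): For every operator $Y$ we have $\lambda_1(\Re Y)=\lim_{r\downarrow0}(\|I+rY\|-1)/r$. Apply (2) with $re^{i\theta}a$ in place of $a$.

(3)$\Rightarrow$(1): Write $z^*z=\sum_ia_i\otimes b_i$. Since this element is self-adjoint, it equals $\sum_i(\Re a_i\otimes\Re b_i-\Im a_i\otimes\Im b_i)$. After rescaling $z$, we thus have $z^*z=\sum_{j=1}^nx_j\otimes y_j$ with self-adjoint contractions $x_j,y_j$. By Lemma \ref{jordan},
\[
\|z\|_\alpha^2=\lim_{\eps\downarrow0}\frac{n+1}{\eps^2}\Big(w_\alpha\big(J(\eps x)\otimes J(\eps y)\big)-1\Big).
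\]
The same formula holds for $\beta$, and (1) follows.
\end{proof}

\begin{cor}\label{BH}
Any two distinct $C^*$-norms on $\B(\ell_2)\otimes\B(\ell_2)$ differ on a tensor $I\otimes I+a\otimes b$ with $a,b\in\B(\ell_2)$. In particular, $\lambda(2)>1$.
\end{cor}

\begin{proof}
Choose isometries $v_1,\dots,v_k$ on $\ell_2$ with $\sum_iv_iv_i^*=I$. For $a\in\M_k(\B(\ell_2))$, put $\hat a=\sum_{i,j}v_ia_{ij}v_j^*$. The row $(v_i\otimes v_j)_{i,j}$ is unitary in every completion, so $\|1+\hat a\otimes\hat b\|_\alpha=\|1+a\otimes b\|_\alpha$ for every $\alpha$. The first assertion now follows from Theorem \ref{ranktwo}. The second follows because the minimal and maximal norms are distinct \cite{JP}.
\end{proof}

\section{The number of $C^*$-norms on $\B(\ell_2)\otimes\B(\ell_2)$}\label{norms}

The comparison of dimensions used in Lemma \ref{lower} also allows us to count $C^*$-norms. Like Ozawa and Pisier \cite{OP}, we work with a lacunary sequence of representations and with ultrafilters.

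\begin{thm}\label{count}
There are exactly $2^{\mathfrak c}$ $C^*$-norms on $\B(\ell_2)\otimes\B(\ell_2)$. Their restrictions to the tensors of rank at most two are pairwise distinct.
\end{thm}

We work in the isomorphic algebra $\B(\HH)\otimes\overline{\B(\HH)}$. Let $\psi_\omega:\B(\HH)\to\mathcal N$ be $\theta_\omega$ followed by the trace-preserving conditional expectation. Let $\Omega$ be the set of odd positive integers, and fix a free ultrafilter $\nu$ containing $\Omega$. For each free ultrafilter $\omega$, the formula
\[
\phi_\omega(a\otimes\overline b)=\tau\big(\psi_\omega(a)\psi_\nu(b)^*\big)=\tau\big(\theta_\omega(a)\psi_\nu(b)^*\big)
\]
defines a state. Indeed, it is a vector state composed with the product of two unital completely positive maps whose ranges commute on $L^2(\mathcal N)$; see \cite[Theorem 3.5.3]{BO}. Let $\pi_\omega$ be its GNS representation, and put
\[
h_\Lambda=\sum_{j=1}^3P_\Lambda X_j\otimes\overline{P_\Omega X_j}.
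\]

\begin{lem}\label{ultra}
If $\Lambda\in\omega$, then $\lambda_1(\pi_\omega(h_\Lambda))\geq2$. If $\Lambda\notin\omega$, then $\lambda_1(\pi_\omega(h_\Lambda))\leq2-\kappa/2$.
\end{lem}

\begin{proof}
If $\Lambda\in\omega$, then $\phi_\omega(h_\Lambda)=\sum_j\tau(\dot X_j^2)=2$.

Suppose that $\Lambda\notin\omega$. Let $\zeta=\sum_{k=1}^ra_k\otimes\overline{b_k}$ satisfy $\phi_\omega(\zeta^*\zeta)=1$, and put $\mu=\phi_\omega(\zeta^*h_\Lambda\zeta)$. We must show that $\mu\leq2-\kappa/2$. Define completely positive maps into $\M_r(\mathcal M_\omega)$ and $\M_r(\mathcal N)$ by
\[
\Theta(a)=\big(\theta_\omega(a_k^*aa_l)\big)_{k,l},\qquad\Psi(b)=\big(\psi_\nu(b_k^*bb_l)\big)_{k,l}.
\]
With $\tau_r=\tr\otimes\tau$, we have
\[
\phi_\omega\big(\zeta^*(a\otimes\overline b)\zeta\big)=\tau_r\big(\Theta(a)\Psi(b)^*\big).
\]
Let $p=\Psi(I)^{1/2}$, and let $\Psi'$ be a pointwise weak$^*$ cluster point of $(p+t)^{-1}\Psi(\cdot)(p+t)^{-1}$ as $t\downarrow0$. Then $\Psi'$ is a completely positive contraction, and $\Psi=p\Psi'(\cdot)p$. The elements $y_j=\Psi'(P_\Omega X_j)$ are self-adjoint, and $\sum_jy_j^2\leq2$ by the Kadison--Schwarz inequality.

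Lift $p$ and $y_j$ to bounded sequences of self-adjoint operators $p_m$ and $y_{j,m}$ on $\HH_m^r$, and define
\[
\xi_m=d_m^{-1/2}P_\Lambda\begin{pmatrix}a_1|_{\HH_m}&\cdots&a_r|_{\HH_m}\end{pmatrix}p_m:\HH_m^r\to\HH .
\]
Then $s:=\lim_\omega\|\xi_m\|_2^2=\tau_r(p\Theta(P_\Lambda)p)\leq1$, and
\[
\lim_\omega\sum_j\|\xi_my_{j,m}\|_2^2\leq2s,\qquad\lim_\omega\sum_j\langle X_j\xi_m,\xi_my_{j,m}\rangle=\mu .
\]
Hence $\lim_\omega\sum_j\|X_j\xi_m-\xi_my_{j,m}\|_2^2\leq4s-2\mu$. Put $A_m=|\xi_m^*|$. Lemma \ref{modulus} with $V=W=\xi_m$, followed by \eqref{poincare}, gives
\begin{equation}\label{almost}
2\kappa\lim_\omega\|A_m-\Pi A_m\|_2^2\leq8s-4\mu .
\end{equation}

The operator $A_m$ is supported on $P_\Lambda\HH$, has rank at most $rd_m$, and has norm at most $cd_m^{-1/2}$ for some $c$ independent of $m$. Therefore $\tr(P_lA_m)\leq cd_m^{-1/2}\min(d_l,rd_m)$, and this trace vanishes for $l\notin\Lambda$. For $m\notin\Lambda$ we obtain
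\[
\|\Pi A_m\|_2^2=\sum_{l\in\Lambda}\frac{\tr(P_lA_m)^2}{d_l}\leq c^2r^2\sum_{l\neq m}\min\Big(\frac{d_l}{d_m},\frac{d_m}{d_l}\Big).
\]
The right side tends to zero by the growth of $(d_m)$. Since $\mathbb N\setminus\Lambda\in\omega$, inequality \eqref{almost} becomes $2\kappa s\leq8s-4\mu$. Thus $\mu\leq(2-\kappa/2)s\leq2-\kappa/2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{count}}]
The algebra has $\mathfrak c$ elements, so it carries at most $2^{\mathfrak c}$ norms. There are $2^{\mathfrak c}$ free ultrafilters $\omega$ containing the set of even integers, and each defines a $C^*$-norm
\[
\|z\|_\omega=\max\{\|z\|_{\min},\|\pi_\omega(z)\|\}.
\]
Let $\Lambda$ be a set of even integers. By \eqref{mingap} and Lemma \ref{ultra}, the spectrum of $h_\Lambda$ in the completion meets $[2,\infty)$ if and only if $\Lambda\in\omega$. So the norm determines $\omega$. The last assertion of the theorem is Corollary \ref{BH}.
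\end{proof}

\section{Remarks and Examples}\label{remarks}

We finish with an application to a classical space and some comments on the main results.

\begin{eg}
The operator Hilbert space $OH_2$ is not $1$-exact. Recall from \cite[Chapter 7]{P03} that an orthonormal basis $o_1,o_2$ of this space satisfies
\[
\|a\otimes o_1+b\otimes o_2\|_{\min}^2=\|a\otimes\overline a+b\otimes\overline b\|_{\min}
\]
for $a,b$ in any $C^*$-algebra. If $E$ is $1$-exact and $\mathcal I$ is a closed ideal in a $C^*$-algebra $\mathcal A$, then the norm of an element of $(\mathcal A/\mathcal I)\otimes_{\min}E$ is the infimum of the norms of its liftings to $\mathcal A\otimes_{\min}E$ \cite[Chapter 17]{P03}. We show that this fails for $OH_2$.

Let $h=\sum_j\dot X_j\otimes\overline{\dot X_j}$. For each infinite $\Lambda$, the assignment $P_\Lambda X_j\mapsto\dot X_j$ extends to a $*$-homomorphism, as one sees by choosing a free ultrafilter containing $\Lambda$. So \eqref{mingap} gives $\lambda_1(h)\leq2-\kappa$ in the minimal tensor product. On the other hand, let $\pi$ be the representation by left and right multiplication on $L^2(\mathcal M_\omega)$. The trace vector shows that $\lambda_1(\pi(h))\geq2$.

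Put $a=J(\eps\dot X)\in\M_5(\mathcal M_\omega)$. For small $\eps$, Lemma \ref{jordan} gives
\[
\|a\otimes o_1+a^*\otimes o_2\|_{\min}^2=2w_{\min}(a\otimes\overline a)<2w_\pi(a\otimes\overline a).
\]
Let $(a_m)$ and $(b_m)$ in $\prod_m\M_{5d_m}$ be liftings of $a$ and $a^*$. The squared norm of the lifted tensor is the supremum over $m$ of the norms of the maps $\xi\mapsto a_m\xi a_m^*+b_m\xi b_m^*$ on Hilbert--Schmidt matrices. Passing to the limit along $\omega$, this supremum is at least the norm of $\xi\mapsto a\xi a^*+a^*\xi a$ on $L^2(\M_5(\mathcal M_\omega))$. That norm is $2w_\pi(a\otimes\overline a)$, so the liftings do not approach the quotient norm.
\end{eg}

\begin{rmk}
The slack in the third coordinate of $B_m$ is essential. Suppose that $BB^*+B^*B=I$. The proof of \cite[Theorem 4.3]{DDM} shows that $B\oplus(-B)$ is unitarily equivalent to a $2\times2$ matrix over a commutative von Neumann algebra. Hence $C^*(B)$ is nuclear. The space built from $(B,B^*)$ as in Section \ref{dilation} embeds in $C(\mathbb U_2)\otimes_{\min}C^*(B)$, so it is $1$-exact. All the solutions of the equation together thus produce only a separable subset of $OS_2$.
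\end{rmk}

\begin{rmk}
Theorem \ref{main} holds in every finite dimension $n\geq2$ with the same $\delta$. Use the basis $\bigoplus_{l\in\Lambda}\bigoplus_{g\in\mathbb U_n}(g_{j1}B_l+g_{j2}B_l^*)$, $1\leq j\leq n$. Its span is Hilbertian and homogeneous, as in Lemma \ref{homog}. A $2\times2$ corner of a unitary matrix is a convex combination of elements of $\mathbb U_2$, and every element of $\mathbb U_2$ occurs as such a corner. So each two-dimensional subspace is completely isometric to $E_\Lambda$, and we may restrict isomorphisms to such a subspace.
\end{rmk}

\begin{rmk}
By \cite{Ki,JNVWY}, the minimal and maximal norms differ on $C^*(\mathbb F_\infty)\otimes C^*(\mathbb F_\infty)$. Theorem \ref{ranktwo} shows that this is detected by a single elementary tensor: there are matrices $a,b$ over $C^*(\mathbb F_\infty)$ with $w_{\max}(a\otimes b)>w_{\min}(a\otimes b)$.
\end{rmk}

We have not tried to optimize the constants, and our method gives no sharp value. Corollary \ref{BH} and \cite{JP} show that $1<\lambda(2)\leq\sqrt2$, which leaves the following problem.

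\begin{que}
What is the value of $\lambda(2)$?
\end{que}

\end{document}
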